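\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Tensor tomography for Gaussian thermostats]{Tensor tomography for Gaussian thermostats without curvature assumptions}
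\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ray transform of an Anosov or simple Gaussian thermostat on a surface is $s$-injective on tensors of every order. A magnetic field may be present, and in the simple case so may an arbitrary connection and Higgs field. For closed surfaces we also determine the range of the adjoint. The proofs rest on showing that the interior of the transport twistor space is strongly pseudoconvex. The injectivity results fail for forces that are quadratic in the velocity.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Gaussian thermostats}
Let $(M,g)$ be a compact connected oriented Riemannian surface, possibly with boundary, and let $SM$ be its unit circle bundle. A real function $\lambda\in C^\infty(SM)$ defines a \emph{thermostat} $(M,g,\lambda)$. Its trajectories are the unit speed solutions of
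\[
D_t\dot\gamma=\lambda(\gamma,\dot\gamma)\,i\dot\gamma,
\]
where $i$ is the rotation by $\pi/2$. The corresponding flow $\phi_t$ on $SM$ is generated by $\G=X+\lambda V$, where $X$ is the geodesic vector field and $V$ generates the rotations of the fibres.

A smooth function on $SM$ has a Fourier expansion $u=\sum_k u_k$, where $u_k$ lies in $\Omega_k=\{u\in C^\infty(SM):Vu=iku\}$. We write $\deg u\le m$ if $u_k=0$ for $|k|>m$; thus $\deg u\le-1$ means $u=0$. The same notation is used for vector and matrix valued functions. We study thermostats with $\deg\lambda\le1$, that is,
\[
\lambda(x,v)=\lambda_0(x)+\langle E(x),iv\rangle
\]
for a function $\lambda_0$ and a vector field $E$ on $M$. These are exactly the thermostats for which $\G$ raises the degree by at most one. The case $\lambda_0=0$ is a \emph{Gaussian thermostat}, and the case $E=0$ is a magnetic flow. Unlike magnetic flows, Gaussian thermostats need not preserve any smooth volume.

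When $M$ is closed, the thermostat is called \emph{Anosov} if $\phi_t$ is an Anosov flow. When $\p M\ne\emptyset$, let $\rho$ be a defining function of $\p M$ that is positive inside $M$. The boundary is \emph{strictly convex} if $\G^2\rho<0$ at all points of $SM$ where $\rho=\G\rho=0$. The thermostat is \emph{simple} if the boundary is strictly convex, every trajectory reaches $\p M$ in finite time, and there are no conjugate points. Thermostats that are simple in the sense of \cite{AZ} have these three properties.

\subsection{Thermostat ray transforms}
The ray transform $If$ of $f\in C^\infty(SM)$ is the collection of integrals of $f$ over all closed orbits if $M$ is closed, and over all orbits joining boundary points otherwise. Symmetric $m$-tensors are identified with the functions of degree at most $m$ whose modes have the parity of $m$, and $I_m$ is the restriction of $I$ to them. For a Gaussian thermostat, $I_m$ is \emph{$s$-injective} if its kernel consists of the tensors $\G u$, where $u$ is a symmetric $(m-1)$-tensor vanishing on $\p M$.

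We shall also allow an \emph{attenuation}, by which we mean a function $\cA\in C^\infty(SM,\C^{n\times n})$ with $\deg\cA\le1$. This is the sum of a connection and a Higgs field, neither of which is assumed to be unitary. For a simple thermostat let $\p_+SM$ and $\p_-SM$ be the sets of inward and outward pointing unit vectors on $\p M$. Given $f\in C^\infty(SM,\C^n)$, we put $I_\cA f=u^f|_{\p_+SM}$, where
\[
(\G+\cA)u^f=f,\qquad u^f|_{\p_-SM}=0 .
\]
For $\cA=0$ this is $-If$. The \emph{nonabelian ray transform} of $\cA$ is $C_\cA=U_\cA|_{\p_-SM}$, where $(\G+\cA)U_\cA=0$ and $U_\cA|_{\p_+SM}=\Id$.

For geodesic flows, $s$-injectivity for all $m$ is due to Paternain, Salo and Uhlmann \cite{PSU1} on simple surfaces, and to Guillarmou \cite{Gu} on Anosov surfaces, following the case $m=2$ in \cite{PSU2}. Ainsworth treated simple magnetic surfaces \cite{Ai1}, and Anosov magnetic surfaces for $m\le2$ \cite{Ai2}. Beaufort \cite{Be} has recently treated higher orders for magnetic flows, in any dimension, under curvature assumptions.

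For Anosov Gaussian thermostats, Dairbekov and Paternain \cite{DP} settled the cases $m=0,1$, and Jane and Paternain \cite{JP} obtained $m=2$ under a curvature assumption. Assylbekov and Zhou \cite{AZ} proved that $I_m$ is $s$-injective, in both the Anosov and the simple case, if the terminator value of a modified Jacobi equation is at least $(m+1)/2$. They raised the problem of removing this hypothesis, which they left open already for $m=2$. Assylbekov and Rea \cite{AR} included attenuations when the thermostat curvature is negative, by extending the Carleman estimates of Paternain and Salo \cite{PS1}. The nonabelian transform is injective up to gauge on simple surfaces \cite{PS2} and on simple magnetic surfaces \cite{Ai1,JKR}. Jathar, Kar and Railo \cite{JKR} record the case of simple Gaussian thermostats as open.

\subsection{Injectivity results for $I_m$}
Our first two theorems remove the hypothesis on the terminator value altogether.

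\begin{Theorem}\label{thm:anosov}
Let $(M,g,\lambda)$ be an Anosov thermostat on a closed oriented surface, with $\deg\lambda\le1$, and let $m\ge0$. If $\deg f\le m$ and $If=0$, then $f=\G u$ for a smooth $u$ with $\deg u\le m-1$. In particular, $I_m$ is $s$-injective for every $m$ and every Anosov Gaussian thermostat.
\end{Theorem}

\begin{Theorem}\label{thm:simple}
Let $(M,g,\lambda)$ be a simple thermostat with $\deg\lambda\le1$, let $\cA$ be an attenuation, and let $m\ge0$. If $\deg f\le m$ and $I_\cA f=0$, then $f=(\G+\cA)u$ for a smooth $u$ with $\deg u\le m-1$ and $u|_{\p SM}=0$. In particular, $I_m$ is $s$-injective for every $m$ and every simple Gaussian thermostat.
\end{Theorem}

\begin{Corollary}\label{cor:nonabelian}
Let $(M,g,\lambda)$ be simple with $\deg\lambda\le1$. If two attenuations satisfy $C_\cA=C_\cB$, then $\cB=\Gamma^{-1}d\Gamma+\Gamma^{-1}\cA\Gamma$ for some $\Gamma\in C^\infty(M,GL(n,\C))$ with $\Gamma|_{\p M}=\Id$.
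\end{Corollary}

These results follow from one statement about the transport equation. Put $X_\perp=[X,V]$, let $K$ be the Gaussian curvature, and let
\[
\K=K+X_\perp\lambda+\lambda^2+\G V\lambda
\]
be the thermostat curvature. For a Gaussian thermostat, $\K=K-\operatorname{div}E$.

\begin{Definition}
A \emph{supersolution} is a positive function $y\in C^\infty(SM)$ such that
\[
\cJ y:=\G^2y+V(\lambda)\,\G y+\K y<0\quad\text{on }SM.
\]
A thermostat is \emph{admissible} if $\deg\lambda\le1$, the boundary is empty or strictly convex, and a supersolution exists.
\end{Definition}

If $\K<0$, then $y=1$ is a supersolution. We shall see that all Anosov thermostats and all simple thermostats have one.

\begin{Theorem}\label{thm:transport}
Let $(M,g,\lambda)$ be admissible and let $\cA$ be an attenuation. There is an integer $m_0$, depending only on these data, with the following property. If $m\ge0$ and $u\in C^\infty(SM,\C^n)$ satisfies
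\[
(\G+\cA)u=f,\qquad \deg f\le m,\qquad u|_{\p SM}=0,
\]
then $\deg u\le\max(m-1,m_0)$. One can take $m_0=-1$ if $\p M\neq\emptyset$, and $m_0=0$ if $M$ is closed and $n=1$.
\end{Theorem}

On closed surfaces the constant $m_0$ cannot be omitted for $n\geq2$, since nontrivial transparent connections exist \cite{Pa}. The bound on the degree of $\lambda$ is optimal as well.

\begin{Proposition}\label{prop:sharp}
Let the geodesic flow of $(M,g)$ be Anosov or simple. There are arbitrarily $C^\infty$-small $\lambda$ with $\deg\lambda\le2$ such that $(M,g,\lambda)$ is Anosov or simple, respectively, and has the following property. There is an $f$ with $\deg f\le2$ and $If=0$ which is not of the form $\G u$ for any smooth $u$ of finite degree with $u|_{\p SM}=0$.
\end{Proposition}

\subsection{Invariant distributions}
Let $M$ be closed, and let $(\cdot,\cdot)$ be the $L^2$ product for the Liouville measure. The adjoint of $\G$ is $-(\G+V(\lambda))$. As in \cite{PSU2,AZ}, surjectivity of $I_m^*$ is expressed by the existence of distributions annihilated by $\G+V(\lambda)$ whose low modes are prescribed.

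\begin{Theorem}\label{thm:invariant}
Let $(M,g,\lambda)$ be an Anosov thermostat on a closed oriented surface with $\deg\lambda\le1$. Let $m\ge0$, and let $f\in C^\infty(SM)$ have $\deg f\le m$. The following are equivalent.
\begin{enumerate}
\item $(f,\G u)=0$ for all smooth $u$ with $\deg u\le m-1$.
\item There is $w\in\mathcal D'(SM)$ with $(\G+V(\lambda))w=0$ and $w_k=f_k$ for $|k|\le m$.
\end{enumerate}
\end{Theorem}

For Gaussian thermostats, the cases of functions and of solenoidal $1$-forms are proved in \cite{AZ}, with $w\in H^{-1}$. Our $w$ has smooth Fourier modes whose $L^2$ norms grow at most polynomially. We do not determine its optimal regularity.

\subsection{The twistor space}
The proofs take place on the \emph{transport twistor space} $Z$ of Bohr and Paternain \cite{BP1}, which was extended to thermostats in \cite{BP2}. It is the closed unit disk bundle of $M$, with a complex structure on its interior $Z^\circ$ that degenerates to $\G$ along $SM$.

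\begin{Theorem}\label{thm:twistor}
Let $(M,g,\lambda)$ be admissible. Then $Z^\circ$ has a smooth exhaustion function that is strictly plurisubharmonic outside a compact set. If $M$ is closed, then $Z^\circ$ is holomorphically convex and its only compact curve is the zero section. If $\p M\ne\emptyset$, then $Z^\circ$ is Stein.
\end{Theorem}

For $\lambda=0$ this answers the question of Bohr, Lefeuvre and Paternain \cite{BLP} whether the twistor space of an Anosov surface has holomorphically convex interior. It also shows that the interior is Stein for every simple surface, in line with the analogy proposed in \cite{BP1}.

The main observation is that a supersolution $y$ makes the function $-\log(y\log|v|^{-1})$ strictly plurisubharmonic near $SM$. Grauert's solution of the Levi problem then gives Theorem~\ref{thm:twistor}. Next, $L^2$ estimates for $\db$ produce fibrewise holomorphic solutions of the adjoint transport equation, and pairing with these shows that the high modes of $u$ vanish.

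The use of fibrewise holomorphic invariant distributions in tensor tomography goes back to \cite{PSU2,Gu}, and an analogy with the Kodaira vanishing theorem already guided \cite{PSU1}. In \cite{PSU2,Gu} the required distributions are obtained as products of simpler ones. That step does not carry over to Gaussian thermostats, because the solutions of $(\G+V(\lambda))w=0$ are not closed under multiplication. Our construction uses neither such products nor the Pestov identity.

\section{Supersolutions}\label{sec:super}

Until Section~\ref{sec:sharp} we assume that $\deg\lambda\le1$. If $\p M\ne\emptyset$, we regard $M=\{\rho\ge0\}$ as a domain in a closed surface, and we extend $g$, $\lambda$ and $\cA$ without increasing degrees. We write $M_\eps=\{\rho\ge-\eps\}$. If $M$ is closed we put $\rho=1$. The letters $c$ and $C$ denote positive constants.

The structure equations are $[V,X_\perp]=X$ and $[X,X_\perp]=-KV$. Put
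\[
H=[V,\G]=-X_\perp+V(\lambda)V .
\]
Then $\G,H,V$ is a frame on $SM$, and expanding the bracket gives
\begin{equation}\label{eq:bracket}
[\G,H]=-\lambda\G-V(\lambda)H+\K V .
\end{equation}
For $p\in SM$ and $\xi\in T^*_pSM$ with $\xi(\G)=0$, let
\[
y_\xi(t)=\xi\big(d\phi_{-t}V(\phi_tp)\big).
\]
Then $\dot y_\xi(t)=-\xi(d\phi_{-t}H(\phi_tp))$, and \eqref{eq:bracket} shows that $y_\xi$ solves
\begin{equation}\label{eq:jacobi}
\ddot y+V(\lambda)\dot y+\K y=0
\end{equation}
along the orbit of $p$. Every solution arises in this way. The points $p$ and $\phi_tp$, $t\neq0$, are conjugate when $d\phi_tV(p)\in\R V+\R\G$. This happens precisely when a nontrivial solution of \eqref{eq:jacobi} vanishes at $0$ and at $t$.

\begin{Proposition}\label{prop:anosov}
An Anosov thermostat has a supersolution.
\end{Proposition}

\begin{proof}
We use the following fact from \cite[Section~4]{DP}: for an Anosov thermostat on a closed surface, $V$ is everywhere transverse to the weak bundles $\R\G\oplus E^u$ and $\R\G\oplus E^s$. Let $\xi^+$ and $\xi^-$ be the continuous $1$-forms with these respective kernels, normalized by $\xi^\pm(V)=1$. Put $y_p^\pm=y_{\xi^\pm_p}$. Invariance of the weak bundles gives
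\[
\xi_p^\pm\circ d\phi_{-t}=y^\pm_p(t)\,\xi^\pm_{\phi_tp}.
\]
Hence $y_p^\pm>0$ and $y_p^\pm(t+\tau)=y_p^\pm(\tau)\,y^\pm_{\phi_\tau p}(t)$. Evaluating the displayed identity on $E^s$ and on $E^u$, we find
\begin{equation}\label{eq:growth}
y_p^+(t)\ge ce^{ct},\qquad y_p^-(-t)\ge ce^{ct}\qquad(t\ge0),
\end{equation}
uniformly in $p$.

The continuous functions $r^\pm=-\xi^\pm(H)$ satisfy $r^\pm(\phi_tp)=\dot y^\pm_p(t)/y_p^\pm(t)$. They are therefore differentiable along the flow, and
\[
\G r^\pm+(r^\pm)^2+V(\lambda)r^\pm+\K=0.
\]
They are nowhere equal, because $\xi^+\neq\xi^-$. By \eqref{eq:growth} and the cocycle identity, $y_p^+(t)/y_p^-(t)\to\infty$ as $t\to\infty$. It follows that $r^+>r^-$.

Let $k=(r^+-r^-)^{-1}$ and define
\[
a^+(p)=\int_0^\infty\frac{k(\phi_tp)}{y_p^+(t)}\,dt,\qquad
a^-(p)=\int_{-\infty}^0\frac{k(\phi_tp)}{y_p^-(t)}\,dt .
\]
These functions are positive and continuous by \eqref{eq:growth}, and the cocycle identity gives $\G a^\pm=r^\pm a^\pm\mp k$. For $y=a^++a^-$ we obtain $\G y=r^+a^++r^-a^-$. Differentiating once more and using the Riccati equations,
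\[
\cJ y=-k(r^+-r^-)=-1.
\]
In particular $y$, $\G y$ and $\G^2y$ are continuous. Split $y$ by a smooth partition of unity subordinate to flow boxes, and mollify each piece in coordinates in which $\G=\p_t$. This approximates $y$, $\G y$ and $\G^2y$ uniformly and simultaneously, and so yields a smooth supersolution.
\end{proof}

\begin{Lemma}\label{lem:genus}
If $M$ is closed and the thermostat is admissible, then $\chi(M)<0$.
\end{Lemma}

\begin{proof}
The function $r=\G y/y$ satisfies $(\G+V(\lambda))r+r^2+\K<0$. Integrating over $SM$ gives
\[
0>\int_{SM}\K=\int_{SM}K+\|\lambda\|^2-\|V\lambda\|^2\ge\int_{SM}K .
\]
The last inequality holds because $\deg\lambda\le1$. Now apply the Gauss--Bonnet theorem.
\end{proof}

\section{The twistor space}\label{sec:twistor}

We first recall from \cite{BP1,BP2} the complex structure on $Z^\circ$ and the holomorphic bundle defined by an attenuation. We then introduce a metric adapted to the degeneration at $SM$.

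\subsection{The complex structure}
Let $\eta_\pm=\frac12(X\pm iX_\perp)$ be the operators of Guillemin and Kazhdan \cite{GK}, and put $\mu_\pm=\eta_\pm+\lambda_{\pm1}V$ as in \cite{AZ}. Then
\[
\G=\mu_-+\lambda_0V+\mu_+,\qquad [V,\mu_\pm]=\pm i\mu_\pm,\qquad H=i(\mu_+-\mu_-).
\]
Let $z$ be a holomorphic coordinate on $M$, with $g=e^{2\sigma}|dz|^2$, and let $\theta$ be the associated angle on the fibres. Then $V=\p_\theta$ and
\begin{equation}\label{eq:mu}
\mu_-=e^{-\sigma-i\theta}(\p_{\bar z}+c_{-1}V),\qquad
\mu_+=e^{-\sigma+i\theta}(\p_z+c_1V),
\end{equation}
where $c_{\pm1}$ are smooth functions of $z$. We also put $c_0=e^\sigma\lambda_0$.

Let $Z=\{(x,v)\in TM:|v|\le1\}$, and let $Z^\circ$ be the subset where $x\notin\p M$ and $|v|<1$. We identify $M$ with the zero section, and $Z\setminus M$ with $SM\times[0,\infty)$ by $(x,v,s)\mapsto(x,e^{-s}v)$. Then $(z,\omega)$, with $\omega=e^{-s+i\theta}$, are smooth coordinates on $Z$, and $|\omega|=|v|$. On $Z\setminus M$ define
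\[
L_1=V+i\p_s,\qquad L_2=e^s\mu_-+\lambda_0V+e^{-s}\mu_+ .
\]
These vector fields commute. Moreover,
\begin{equation}\label{eq:L2}
L_2=\lambda_0V+\cosh s\,(\mu_++\mu_-)+i\sinh s\,H=\G+isH+O(s^2).
\end{equation}
Here and below $O(s^k)$ stands for $s^k$ times a function, or an $s$-dependent vector field on $SM$, that is smooth up to $s=0$.

We have $L_1=-2i\bar\omega\p_{\bar\omega}$ and $V=i(\omega\p_\omega-\bar\omega\p_{\bar\omega})$. The vector fields
\begin{align*}
Y_1&=(1-|\omega|^2)\p_{\bar\omega},\\
Y_2&=\omega L_2=e^{-\sigma}\big(\p_{\bar z}+\omega^2\p_z+(c_{-1}+c_0\omega+c_1\omega^2)V\big)
\end{align*}
are smooth across $\omega=0$. A change of the coordinate $z$ multiplies each of them by a function of modulus one. Their span is involutive, and $Y_1,Y_2,\bar Y_1,\bar Y_2$ are linearly independent where $|\omega|<1$. By the Newlander--Nirenberg theorem, $Z^\circ$ is a complex surface with $T^{0,1}=\operatorname{span}(Y_1,Y_2)$. We give it the Hermitian metric $h$ for which $Y_1,Y_2$ are orthonormal.

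The fibres of $\pi:Z^\circ\to M$ and the zero section are complex curves, with their usual complex structures. A local holomorphic defining function $t$ of the zero section is holomorphic in $\omega$, so $t/\omega$ is smooth and does not vanish near $\omega=0$.

\subsection{Three holomorphic bundles}
For an attenuation $\cA$ put $\cA(s)=e^s\cA_{-1}+\cA_0+e^{-s}\cA_1$. Let $a$ be the matrix valued $(0,1)$-form with
\[
a(Y_1)=0,\qquad a(Y_2)=\omega\cA(s).
\]
It is smooth, since $\omega\cA(s)$ is a polynomial in $\omega$ with coefficients smooth in $z$. Because $L_1$ commutes with $L_2+\cA(s)$, we have $(\db+a)^2=0$. Thus $\db+a$ makes $Z^\circ\times\C^n$ into a holomorphic vector bundle $\cE_\cA$. We give it the standard metric of $\C^n$.

The second bundle is the anticanonical bundle $K_Z^{-1}=\Lambda^2T^{1,0}$, with the metric induced by $h$.

The third is the line bundle $\cI=\mathcal O(-M)$, whose holomorphic sections are the holomorphic functions $t$ vanishing on the zero section. It has the smooth metric $|t|^2/|v|^2$. Its curvature form $\kappa_0$ is smooth, and equals $i\p\db\log|v|^2$ away from the zero section.

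\subsection{Uniform bounds}
For a real function $\varphi$ and $(0,1)$ vector fields $Y,Y'$, the Levi form is
\begin{equation}\label{eq:levi}
\Lev\varphi(Y,Y')=\p\db\varphi(\bar Y',Y)=\bar Y'Y\varphi-[\bar Y',Y]^{0,1}\varphi .
\end{equation}
We abbreviate $\Lev\varphi(Y,Y)$ to $\Lev\varphi(Y)$, and we identify Hermitian forms with real $(1,1)$-forms.

Let $\cV$ be the space of smooth complex vector fields on $Z$ that are multiples of $\G$ at the points of $SM$. It is closed under brackets. Near $SM$ it has the basis $\G,\ sH,\ sV,\ s\p_s$ over the smooth functions. By \eqref{eq:L2}, another basis is $sL_1,\ L_2,\ s\bar L_1,\ \bar L_2$. Consequently $Y_1,Y_2,\bar Y_1,\bar Y_2$ form a local basis of $\cV$ everywhere on $Z$. Call a tensor field on $Z^\circ$ \emph{tame} if its components in these frames extend smoothly to $Z$.

\begin{Lemma}\label{lem:tame}
\begin{enumerate}
\item Tame tensors are bounded with respect to $h$. The operators $\p$ and $\db$ preserve tame forms.
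\item If $\chi(s)$ is smooth up to $s=0$, then $|\Lev\chi(s)|_h\le Cs$ near $SM$.
\item The volume form $dV_h$ is comparable to $(1-|v|^2)^{-3}$ times a smooth volume form on $Z$.
\item The curvatures of $\cE_\cA$, $K_Z^{-1}$ and $\cI$ are tame.
\end{enumerate}
\end{Lemma}

\begin{proof}
The space $Z$ is compact, and the brackets of the frame fields have coefficients that are smooth on $Z$. This proves (1). Fields in $\cV$ are tangent to $SM$, so they map $\chi(s)$ to a function divisible by $s$, and they preserve such functions. Hence (2) follows from \eqref{eq:levi}. Statement (3) is read off from the basis $\G,sH,sV,s\p_s$.

For (4), suppose that the $\db$-operator of a Hermitian holomorphic bundle is $\db+a$ in a unitary frame, with $a$ tame. Then its Chern connection is $d+a-a^*$, whose curvature is tame by (1). This applies to $\cE_\cA$. It also applies to $K_Z^{-1}$ in the frame $\bar Y_1\wedge\bar Y_2$, because $\db_Y\bar Y_k=[Y,\bar Y_k]^{1,0}$. Finally, $\kappa_0$ is smooth on $\{|v|<1\}$ up to $\p M$, since the construction extends over $M_\eps$. Near $SM$ it equals $-2i\p\db s$, which is tame.
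\end{proof}

\section{Pseudoconvexity}\label{sec:convex}

In this section the thermostat is admissible, $y$ is a supersolution, and $q=\log y$.

\subsection{The exhaustion function}
The following computation is the heart of the paper.

\begin{Proposition}\label{prop:levi}
The function $\varphi_0=-\log s-q$ satisfies $\Lev\varphi_0\ge ch$ for all small $s>0$.
\end{Proposition}

\begin{proof}
We have
\[
L_1\varphi_0=-\frac is+O(1),\qquad L_2\varphi_0=-\G q+O(s).
\]
Hence $Y^{0,1}\varphi_0=O(1)$ for every $Y\in\cV$, and in particular for $Y=\G$. It follows that $Y^{0,1}\varphi_0=O(s^{-1})$ for every smooth vector field $Y$. From $V=\frac12(L_1+\bar L_1)$ and $H=(L_2-\bar L_2)/(2i\sinh s)$ we get the more precise formulas
\[
V^{0,1}\varphi_0=-\frac{i}{2s}+O(1),\qquad H^{0,1}\varphi_0=\frac{i\,\G q}{2s}+O(1).
\]

Next we compute the brackets. Clearly $[\bar L_1,L_1]=0$. Since $\bar L_1=2V-L_1$ and $[L_1,L_2]=0$, equations \eqref{eq:L2} and \eqref{eq:bracket} give
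\begin{align*}
[\bar L_1,L_2]&=2[V,L_2]=2H+O(s),\\
[\bar L_2,L_2]&=2is\big(-\lambda\G-V(\lambda)H+\K V\big)+O(s^2).
\end{align*}
Substituting in \eqref{eq:levi}, we obtain
\begin{align*}
\Lev\varphi_0(L_1,L_1)&=s^{-2}+O(1),\\
\Lev\varphi_0(L_2,L_1)&=-is^{-1}\G q+O(1),\\
\Lev\varphi_0(L_2,L_2)&=-\G^2q-V(\lambda)\G q-\K+O(s).
\end{align*}
In the frame $(sL_1,L_2)$ the Levi form therefore has the matrix
\[
\begin{pmatrix}1& i\,\G q\\ -i\,\G q&-\G^2q-V(\lambda)\G q-\K\end{pmatrix}+O(s).
\]
The determinant of the leading term is
\[
-\G^2q-(\G q)^2-V(\lambda)\G q-\K=-\frac{\cJ y}{y}>0 .
\]
So the leading term is positive definite, uniformly on the compact manifold $SM$. The frame $(sL_1,L_2)$ is $h$-orthogonal, and its lengths are bounded above and below near $s=0$. The proposition follows.
\end{proof}

The next lemma deals with the part of $\p Z$ that lies over $\p M$. We regard $\rho$ as a function on $Z$.

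\begin{Lemma}\label{lem:rho}
For all $(0,1)$ vectors $Y$ on $Z^\circ$,
\[
\Lev(-\log\rho)(Y)\ge\frac{|Y\rho|^2}{2\rho^2}-C|Y|_h^2 .
\]
\end{Lemma}

\begin{proof}
We may work over finitely many compact coordinate patches. Note that $Y_1\rho=0$, and put $b=|Y_2\rho|$. The brackets of the frame fields have bounded coefficients, and $[\bar Y_1,Y_1]^{0,1}$ is tangent to the fibres. So \eqref{eq:levi} gives
\begin{gather*}
\Lev\rho(Y_1)=0,\qquad|\Lev\rho(Y_1,Y_2)|\le Cb,\\
\Lev\rho(Y_2)\le\operatorname{Re}\bar Y_2Y_2\rho+Cb .
\end{gather*}
Consider a point of $Z$ where $\rho=b=0$. There $\rho_{\bar z}+\omega^2\rho_z=0$ and $d\rho\ne0$, which forces $|\omega|=1$. On $SM$ we have $Y_2=\omega\G$. Hence $\G\rho=0$ at this point, and $\bar Y_2Y_2\rho=\G^2\rho<0$ by strict convexity. By compactness, $\operatorname{Re}\bar Y_2Y_2\rho\le C(b+\rho)$ everywhere.

For $Y=a_1Y_1+a_2Y_2$ we have $|Y\rho|=b|a_2|$. The estimates above thus yield
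\[
\Lev\rho(Y)\le C\big(|Y\rho|\,|Y|_h+\rho|Y|_h^2\big).
\]
Insert this in $\Lev(-\log\rho)(Y)=\rho^{-2}|Y\rho|^2-\rho^{-1}\Lev\rho(Y)$, and absorb the mixed term.
\end{proof}

\begin{Proposition}\label{prop:exhaustion}
There are an integer $N\ge1$ and a smooth exhaustion function $\Phi$ of $Z^\circ$ such that $\Lev\Phi\ge h$ outside a compact set, and
\[
\Phi+N\log(1-|v|^2)+\log\rho\quad\text{is bounded.}
\]
\end{Proposition}

\begin{proof}
Extend $q$ to a smooth function on $Z$ that is independent of $s$ near $SM$. Put
\[
\varphi=-\log(1-|v|^2)-q+C_0|v|^2 ,
\]
where $C_0$ is so large that $C_0|v|^2-q$ is subharmonic on every fibre. Then $\varphi$ is strictly subharmonic on every fibre. Near $SM$, the difference $\varphi-\varphi_0$ is a smooth function of $s$. By Proposition~\ref{prop:levi} and Lemma~\ref{lem:tame}(2), there is $s_0>0$ such that $\Lev\varphi\ge ch$ for $0<s\le s_0$. If $M$ is closed, take $\Phi=N\varphi$ with $N$ large.

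Suppose that $\p M\ne\emptyset$. For small $\delta$, consider the compact set $\{|v|\le e^{-s_0},\ 0\le\rho\le\delta\}$. On it $Y_2\rho\ne0$, so the equation $Y\rho=0$ defines the fibre direction, on which $\Lev\varphi$ is positive. Hence, on this set,
\[
\Lev\varphi(Y)\ge c|Y|_h^2-C|Y\rho|^2 .
\]
Let $\Phi=N\varphi-\log\rho$, with $N$ large. By Lemma~\ref{lem:rho}, $\Lev\Phi\ge h$ for $s\le s_0$. On the interior points of the compact set just considered,
\[
\Lev\Phi(Y)\ge|Y|_h^2+\big(\tfrac12\rho^{-2}-NC\big)|Y\rho|^2 .
\]
The last term is nonnegative when $\rho$ is small enough. The remaining points form a relatively compact subset of $Z^\circ$.
\end{proof}

\subsection{Compact curves}
We use the following form of the solution of the Levi problem.

\begin{Theorem}[Grauert \cite{Gr1,Gr2}, Narasimhan \cite{Na}]\label{thm:grauert}
Let $W$ be a connected noncompact complex surface with a smooth exhaustion function that is strictly plurisubharmonic outside a compact set. Then $W$ is holomorphically convex, and the union $S$ of its compact curves is a compact analytic set. There is a proper holomorphic map from $W$ onto a Stein space which maps $W\setminus S$ biholomorphically onto the complement of a finite set.
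\end{Theorem}

In particular, $W$ is Stein if $S=\emptyset$. In general, the differentials of global holomorphic functions span the holomorphic cotangent space at each point of $W\setminus S$.

\begin{proof}[Proof of Theorem~\ref{thm:twistor}]
By Proposition~\ref{prop:exhaustion} and Theorem~\ref{thm:grauert}, it remains to find the compact curves. The complex orientation of $Z^\circ$ is the product of the orientations of the base and the fibre, as one sees along the zero section.

Let $D\subset Z^\circ$ be an irreducible compact curve. It is not contained in a fibre, since the fibres are disks. The degree $d$ of $\pi|_D$ is the intersection number of $D$ with any fibre. Choosing a fibre that meets $D$, we see by positivity of intersections that $d>0$. So $D$ projects onto the interior of $M$, which is possible only if $M$ is closed.

In that case $Z^\circ$ retracts to $M$, so $[D]=d[M]$. The normal bundle of $M$ is $TM$, and Lemma~\ref{lem:genus} gives
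\[
D\cdot M=d\,\chi(M)<0 .
\]
Distinct irreducible curves have nonnegative intersection number. Hence $D=M$.
\end{proof}

\subsection{A positive line bundle}

\begin{Proposition}\label{prop:weight}
There are $\Psi\in C^\infty(Z^\circ)$ and an integer $N_1\ge1$ such that $\Psi-N_1\Phi$ is bounded and
\[
\kappa:=\kappa_0+i\p\db\Psi\ge h\quad\text{on }Z^\circ .
\]
Moreover, $Z^\circ$ has a smooth plurisubharmonic exhaustion function.
\end{Proposition}

\begin{proof}
Suppose first that $M$ is closed. The degree of $\cI|_M$ is $-\chi(M)>0$. Hence there is $\psi\in C^\infty(M)$ such that $\kappa_0|_M+i\p\db\psi>0$ on $M$. At points of $M$ the form $i\p\db|v|^2$ is semipositive, and its kernel is $TM$. Put $\psi_0=\psi\circ\pi+C|v|^2$. For large $C$, the form $\kappa_1=\kappa_0+i\p\db\psi_0$ satisfies $\kappa_1\ge ch$ on an open neighbourhood $U$ of $M$.

If $\p M\ne\emptyset$, put $\psi_0=0$, $\kappa_1=\kappa_0$ and $U=\emptyset$. In both cases $U$ contains all compact curves, and $\kappa_1\ge-Ch$ on $Z^\circ$ by Lemma~\ref{lem:tame}.

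Choose $t_0$ such that $\Lev\Phi\ge h$ on $\{\Phi\ge t_0\}$. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,t_0]$ and has derivative $1$ on $[t_0+1,\infty)$. By Theorem~\ref{thm:grauert} there are finitely many holomorphic functions $f_l$ on $Z^\circ$ such that $\sum|f_l|^2$ is strictly plurisubharmonic on the compact set $\{\Phi\le t_0+1\}\setminus U$. Take $\zeta\in C_c^\infty(Z^\circ)$ equal to $1$ near $\{\Phi\le t_0+1\}$. For small $\delta>0$, the function
\[
\Phi_1=\chi(\Phi)+\delta\zeta\sum|f_l|^2
\]
is a plurisubharmonic exhaustion, and $\Lev\Phi_1\ge ch$ outside $U$. Also $\Phi_1-\Phi$ is bounded.

For large $N_2$ we now have $\kappa_1+N_2\,i\p\db\Phi_1\ge c'h$ everywhere, with some $c'>0$. To reach the normalization $\kappa\ge h$ we replace $h$, from now on, by the constant multiple $\min(1,c')\,h$. This affects only the constants in the earlier statements. The function $\Psi=\psi_0+N_2\Phi_1$ then has the required properties, with $N_1=N_2$.
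\end{proof}

\section{Fibrewise holomorphic solutions}\label{sec:solve}

For an attenuation $\cB$, the operator $Q=\G+\cB$ splits as $Q_{-1}+Q_0+Q_1$, where $Q_l:\Omega_k\to\Omega_{k+l}$ and
\[
Q_{\pm1}=\mu_\pm+\cB_{\pm1},\qquad Q_0=\lambda_0V+\cB_0 .
\]
Call a formal series $w=\sum w_k$, with $w_k\in\Omega_k$, \emph{tempered} if $\|w_k\|_{L^2(SM)}$ grows at most polynomially in $|k|$. Such a series defines a distribution. The operator $Q$ acts on it mode by mode:
\[
(Qw)_k=Q_{-1}w_{k+1}+Q_0w_k+Q_1w_{k-1}.
\]

\begin{Proposition}\label{prop:solve}
Let the thermostat be admissible and let $Q=\G+\cB$. There is an integer $j_0\ge3$ with the following property. For every $j\ge j_0$ and every $\C^n$-valued $\gamma\in\Omega_{j-1}$, there is a tempered series $w=\sum_{k\ge j}w_k$ with $Qw=\gamma$.
\end{Proposition}

The proof uses the $L^2$ existence theorem of H\"ormander, in the form given by Demailly.

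\begin{Theorem}[{\cite[Th\'eor\`eme 4.1]{De1}, \cite[Chapter VIII, Theorems 5.2 and 6.1]{De2}}]\label{thm:L2}
Let $(W,\kappa)$ be a K\"ahler surface, not necessarily complete, that has a smooth plurisubharmonic exhaustion function. Let $\cF$ be a Hermitian holomorphic vector bundle on $W$ with $i\Theta(\cF)\ge\kappa\otimes\Id$ in the sense of Nakano. For every smooth, square integrable, $\db$-closed $\cF$-valued $(2,1)$-form $\eta$, there is a smooth $\cF$-valued $(2,0)$-form $w$ with $\db w=\eta$ and $\|w\|_{L^2}\le\|\eta\|_{L^2}$.
\end{Theorem}

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
Admissibility is an open condition. If $\p M\ne\emptyset$, we may therefore extend $\gamma$ and work over $M_\eps$ for a small $\eps>0$. In this proof $Z$, $\rho$ and $\Psi$ then refer to $M_\eps$, so that $\rho$ has a positive lower bound on the original surface.

Multiply the metric of $\cI$ by $e^{-\Psi}$. Its curvature becomes the K\"ahler form $\kappa$ of Proposition~\ref{prop:weight}. Let
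\[
\cF=\cE_\cB\otimes K_Z^{-1}\otimes\cI^{j}.
\]
By Lemma~\ref{lem:tame}, the curvature of $\cE_\cB\otimes K_Z^{-1}$ is bounded with respect to $h$, and $h\le\kappa$. Hence there is $j_0\ge3$ such that $i\Theta(\cF)\ge\kappa\otimes\Id$ for all $j\ge j_0$.

Define an $\cE_\cB$-valued $(0,1)$-form $\eta$ by
\[
\eta(L_1)=0,\qquad\eta(L_2)=e^{-(j-1)s}\gamma .
\]
It is closed for the $\db$-operator of $\cE_\cB$, because $[L_1,L_2]=0$ and $L_1(e^{-(j-1)s}\gamma)=0$. If $\gamma=\tilde\gamma(z)e^{i(j-1)\theta}$ locally, then $\eta(Y_1)=0$ and $\eta(Y_2)=\tilde\gamma(z)\omega^j$. So $\eta$ is a smooth closed $(0,1)$-form on $Z^\circ$ with values in $\cE_\cB\otimes\cI^j$, and
\[
|\eta|_\kappa\le|\eta|_h\le C|v|^j .
\]

Forms of type $(0,l)$ with values in $\cE_\cB\otimes\cI^j$ are the same as forms of type $(2,l)$ with values in $\cF$. We measure the form degree with $\kappa$ and the factor $K_Z^{-1}$ with $h$. The resulting ratio of determinants converts $dV_\kappa$ into $dV_h$. Hence the squared $L^2$ norm of $\eta$ is
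\[
\int_{Z^\circ}|\eta|_\kappa^2\,|v|^{-2j}e^{-j\Psi}\,dV_h .
\]
By Propositions~\ref{prop:exhaustion} and~\ref{prop:weight}, $e^{-\Psi}$ is comparable to $\rho^{N_1}(1-|v|^2)^{NN_1}$. Since $j\ge3$, the integral is finite by Lemma~\ref{lem:tame}(3).

Theorem~\ref{thm:L2} now gives a smooth function $w:Z^\circ\to\C^n$, vanishing to order $j$ on the zero section, such that
\begin{equation}\label{eq:dbar}
L_1w=0,\qquad(L_2+\cB(s))w=e^{-(j-1)s}\gamma,
\end{equation}
and
\begin{equation}\label{eq:estimate}
\int_{Z^\circ}|w|^2|v|^{-2j}e^{-j\Psi}\,dV_h<\infty .
\end{equation}
By the first equation in \eqref{eq:dbar}, $w$ is holomorphic on the fibres. Hence
\[
w=\sum_{k\ge j}e^{-ks}w_k,\qquad w_k\in\Omega_k .
\]
We have $L_2+\cB(s)=e^sQ_{-1}+Q_0+e^{-s}Q_1$. Comparing Fourier modes in the second equation therefore gives $Q\sum w_k=\gamma$.

Finally, restrict \eqref{eq:estimate} to $s\le1$ and to the original surface. With $\ell=jNN_1-3\geq 0$, Parseval's identity yields
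\[
\sum_{k\ge j}\|w_k\|_{L^2(SM)}^2\int_0^1e^{-2ks}s^\ell\,ds<\infty .
\]
The integral is at least $ck^{-\ell-1}$. Thus $\|w_k\|^2\le Ck^{\ell+1}$, and the series is tempered.
\end{proof}

\section{Injectivity of the operators $\mu_\pm+\cA_{\pm1}$}

The next lemma is a standard consequence of the Cauchy--Riemann form of these operators. For versions of it see \cite{GK}, \cite[Section 6]{AZ} and \cite{AR}.

\begin{Lemma}\label{lem:mu}
Let $u\in\Omega_k$ be $\C^n$-valued and satisfy $(\mu_++\cA_1)u=0$. Then $u=0$ in each of the following cases:
\begin{enumerate}
\item $\p M\ne\emptyset$ and $u|_{\p SM}=0$;
\item $M$ is closed, $\chi(M)<0$, $n=1$ and $k\ge1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $u=\tilde u(z)e^{ik\theta}$ locally. By \eqref{eq:mu}, the equation takes the form $\p_z\tilde u+B\tilde u=0$ for a smooth matrix $B$. Locally there is a smooth invertible matrix $R$ with $\p_zR+BR=0$, and then $R^{-1}\tilde u$ is antiholomorphic. In particular, $u$ vanishes identically if it vanishes over an open subset of $M$.

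In case (1), $R^{-1}\tilde u$ vanishes on a boundary arc, hence near that arc. So $u=0$.

In case (2), $u$ is a section of the $k$-th power of the canonical bundle of $M$, which has degree $-k\chi(M)>0$. If $u\not\equiv0$, all its zeros are isolated and have negative index. This is impossible, since the indices add up to the degree.
\end{proof}

Complex conjugation exchanges $\Omega_k$ with $\Omega_{-k}$ and $\mu_+$ with $\mu_-$. The corresponding statement for $\mu_-+\cA_{-1}$ follows.

\section{Injectivity of $I_m$ and surjectivity of $I_m^*$}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Let $P=\G+\cA$. Its formal adjoint is $-Q$, where
\[
Q=\G+V(\lambda)-\cA^* .
\]
The function $V(\lambda)\Id-\cA^*$ is again an attenuation, so Proposition~\ref{prop:solve} applies to $Q$. Let $k\ge\max(m,j_0-1)$, and choose a tempered series $w=\sum_{l\ge k+1}w_l$ with $Qw=u_k$.

Each $u_l$ vanishes on $\p SM$, so we can integrate by parts in each mode:
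\begin{align*}
\|u_k\|^2&=\sum_l\big(u_l,\ Q_{-1}w_{l+1}+Q_0w_l+Q_1w_{l-1}\big)\\
&=-\sum_l\Big[(P_1u_l,w_{l+1})+(P_0u_l,w_l)+(P_{-1}u_l,w_{l-1})\Big]\\
&=-\sum_l(f_l,w_l).
\end{align*}
The rearrangement in the last step is allowed. Indeed, $u$ is smooth, so the norms $\|P_iu_l\|$ decay faster than any power of $|l|$, while $w$ is tempered. Now $f_l=0$ for $l>m$ and $w_l=0$ for $l\le k$. Since $k\ge m$, we conclude that $u_k=0$.

The same argument, applied to $\bar u$ and $\bar\cA$, disposes of the negative modes. This proves the first assertion.

For the second, suppose that $k\ge m$ and that $u_l=0$ for all $l>k$. Then
\[
(\mu_++\cA_1)u_k=f_{k+1}=0 .
\]
By Lemmas~\ref{lem:mu} and~\ref{lem:genus}, $u_k=0$ if $\p M\ne\emptyset$, and also if $M$ is closed, $n=1$ and $k\ge1$. Descending induction on $k$, together with its conjugate version, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
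An Anosov flow on $SM$ is orbit equivalent to the geodesic flow of a hyperbolic surface \cite{Gh}, and is therefore transitive. For a transitive Anosov flow, the smooth Liv\v sic theorem \cite{LMM} says that a smooth function with vanishing integrals over all closed orbits is a smooth coboundary. Thus $f=\G u$ with $u\in C^\infty(SM)$.

The thermostat is admissible by Proposition~\ref{prop:anosov}. Theorem~\ref{thm:transport} gives $\deg u\le\max(m-1,0)$, which is the claim for $m\ge1$. If $m=0$, then $f=\G u=du$ is both a function on $M$ and a $1$-form, so $f=0$.

For a Gaussian thermostat, $\G=\mu_++\mu_-$ changes the parity of the modes. If $f$ is a symmetric $m$-tensor, we may therefore discard the modes of $u$ that have the parity of $m$. What remains is a symmetric $(m-1)$-tensor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
If (2) holds and $\deg u\le m-1$, then $\deg\G u\le m$. Hence $(f,\G u)=(w,\G u)=0$.

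For the converse let $Q=\G+V(\lambda)$. We claim that for every $k\ge1$ and every $\gamma\in\Omega_k$ there is a tempered series $w=\sum_{l\ge k+1}w_l$ with $Qw=\gamma$. For $k\ge j_0-1$ this is Proposition~\ref{prop:solve}, and we proceed by descending induction.

The operator $Q_{-1}:\Omega_{k+1}\to\Omega_k$ is elliptic. Its adjoint $-\mu_+:\Omega_k\to\Omega_{k+1}$ is injective by Lemma~\ref{lem:mu}. So there is $w_{k+1}\in\Omega_{k+1}$ with $Q_{-1}w_{k+1}=\gamma$. The remainder $\gamma-Qw_{k+1}$ lies in $\Omega_{k+1}\oplus\Omega_{k+2}$, where the inductive hypothesis applies. This proves the claim. Since $Q$ is real, the conjugate statement holds for $k\le-1$.

Condition (1) says that $(Qf)_k=0$ for $|k|\le m-1$. If $m=0$, we have $(Qf)_0=\lambda_0Vf=0$. In all cases, $Qf$ is a finite sum of modes with $|k|\ge\max(m,1)$. By the claim, $Qf=Qw'$ for a tempered series $w'$ with $w'_l=0$ for $|l|\le m$. Take $w=f-w'$.
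\end{proof}

\section{Results for surfaces with boundary}

To apply Theorem~\ref{thm:transport} to a simple thermostat, we need a supersolution and a regularity statement.

\begin{Proposition}\label{prop:simple}
A simple thermostat has a supersolution.
\end{Proposition}

\begin{proof}
For small $\eps>0$ the thermostat on $M_\eps$ is simple too. Indeed, strict convexity is an open condition. If the lengths of trajectories in $M_\eps$ were unbounded as $\eps\to0$, a limit would give a trapped trajectory in $M$. Conjugate points are separated by a time bounded away from zero, so pairs of them in $M_\eps$ would likewise accumulate at a pair in $M$.

Let $p$ be an interior point of $SM_\eps$, and let $\tau_-(p)<0<\tau_+(p)$ be the times at which its orbit reaches the boundary. By strict convexity the orbit does so transversally, so $\tau_\pm$ are smooth. There are no conjugate points, so the problem
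\[
\ddot y_p+V(\lambda)\dot y_p+\K y_p=-1,\qquad y_p(\tau_-)=y_p(\tau_+)=0
\]
has a unique solution, and it depends smoothly on $p$.

For the same reason, \eqref{eq:jacobi} has a solution $y_0$ that is positive on $[\tau_-,\tau_+]$. At a critical point of $y_p/y_0$, its second derivative equals $-1/y_0<0$. So this quotient has no interior minimum, and $y_p>0$ on $(\tau_-,\tau_+)$.

By uniqueness, $y(p):=y_p(0)$ satisfies $y(\phi_tp)=y_p(t)$. Thus $y$ is smooth and positive on $SM$, and $\cJ y=-1$.
\end{proof}

The next lemma is the fold argument of Pestov and Uhlmann \cite{PU}; see \cite{AR} for Gaussian thermostats. We include a proof for completeness.

\begin{Lemma}\label{lem:regularity}
Let the thermostat be simple, and let $f\in C^\infty(SM,\C^n)$ satisfy $I_\cA f=0$. Then $u^f\in C^\infty(SM,\C^n)$ and $u^f|_{\p SM}=0$.
\end{Lemma}

\begin{proof}
The vanishing on $\p SM$ is the hypothesis. The exit time, and hence $u^f$, is smooth away from the vectors tangent to $\p M$. Let $p$ be such a vector.

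In a flow box around $p$, the function $\rho$ has a nondegenerate maximum along the orbit of $p$, and $d\rho\ne0$. By the Morse lemma with parameters, there are coordinates $(t,x_1,x_2)$ centred at $p$ in which $\G$ is a nonzero multiple of $\p_t$ and $\rho=x_1-t^2$.

Extend $f$ smoothly. Near $p$, choose a smooth solution $u'$ of $(\G+\cA)u'=f$ and a smooth invertible solution $R$ of $(\G+\cA)R=0$. The function $a=R^{-1}(u^f-u')$ is independent of $t$ on $\{x_1\ge t^2\}$. On $\{x_1=t^2\}$ it agrees with the smooth function $-R^{-1}u'$. Hence $a(t^2,x_2)$ is smooth in $(t,x_2)$ and even in $t$. By Whitney's theorem on even functions, $a$ is smooth on $\{x_1\ge0\}$. Therefore $u^f=u'+Ra$ is smooth near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By Proposition~\ref{prop:simple} and Lemma~\ref{lem:regularity}, Theorem~\ref{thm:transport} applies to $u^f$. It gives $\deg u^f\le m-1$. The assertion about $I_m$ follows by the parity argument used for Theorem~\ref{thm:anosov}.
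\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonabelian}]
We use the usual pseudolinearization, as in \cite{PS2,AR}. Put $\Gamma=U_\cA U_\cB^{-1}$ and $u=\Gamma-\Id$. Then
\[
\G u+\cA u-u\cB=\cB-\cA,\qquad u|_{\p SM}=0 .
\]
The map $u\mapsto\cA u-u\cB$ is an attenuation on $\C^{n\times n}$, and the right side has degree at most one. By Theorem~\ref{thm:simple} and uniqueness for the transport equation, $u$ is smooth and has degree at most zero. So $\Gamma$ is a smooth invertible matrix function on $M$, and the equation becomes $d\Gamma+\cA\Gamma=\Gamma\cB$.
\end{proof}

\section{Thermostats of degree two}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\beta$ be a nonzero real $1$-form that is compactly supported in the interior of $M$, and regard it as a function on $SM$. Its pointwise norm $|\beta|_g$ is a function on $M$, and $\beta^2+(V\beta)^2=|\beta|_g^2$. Assume that $|\beta|_g<1$, and define
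\[
\lambda=\frac{X\beta\,V\beta-\frac12(1+\beta)\,VX\beta}{1-|\beta|_g^2},\qquad
f=\frac{(1-\beta)\,X\beta-\frac12V\beta\,VX\beta}{1-|\beta|_g^2}.
\]
Both functions are real and have degree at most three. The third Fourier modes of the two numerators are
\[
(X\beta)_2\,i\beta_1-\tfrac12\beta_1\,2i(X\beta)_2=0
\]
and
\[
-\beta_1(X\beta)_2-\tfrac12\,i\beta_1\,2i(X\beta)_2=0 .
\]
Hence $\deg\lambda\le2$ and $\deg f\le2$.

Using $(V\beta)^2=|\beta|_g^2-\beta^2$, we compute
\begin{align*}
(1-|\beta|_g^2)(X+\lambda V)\beta&=(1-\beta^2)X\beta-\tfrac12(1+\beta)V\beta\,VX\beta\\
&=(1-|\beta|_g^2)(1+\beta)f .
\end{align*}
Thus $\G u_*=f$ for $u_*=\log(1+\beta)$. Since $u_*$ vanishes on $\p SM$, we have $If=0$.

The function $u_*$ has infinite degree. Indeed, on a fibre where $\beta\ne0$, the derivative $Vu_*=V\beta/(1+\beta)$ is a rational function of $e^{i\theta}$. It has a pole at each of the nonzero complex roots of $1+\beta$, because $(V\beta)^2=|\beta|_g^2-1\ne0$ there.

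Scaling $\beta$ makes $\lambda$ as small as we wish, and the Anosov property and simplicity persist under small perturbations. Suppose that $\G u=f$ with $u$ smooth and $u|_{\p SM}=0$. Then $u-u_*$ is constant along orbits. In the Anosov case it is constant by transitivity, and in the simple case it is zero. So $u$ has infinite degree as well.
\end{proof}

\end{document}
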